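\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\eps}{\varepsilon}
\newcommand{\sect}[1]{\begin{center}{\bf\Large #1}\end{center}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
2020 Mathematics Subject Classification 11M41, 11M26, 11E45, 11F41

\begin{center}
{\bf\large On the zeros of Epstein zeta-functions of arbitrarily large degree\\ on the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\K$ be a totally real field of degree $n$. The Epstein zeta-function of a positive definite binary quadratic form over $\K\otimes\R$ satisfies a functional equation of the Riemann type of degree $2n$. We prove that, for almost every form, a positive proportion of its zeros lie on the critical line. The lower bound for the proportion does not depend on the field or on the degree. The main step is an asymptotic formula for the mean square on the critical line.
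\end{abstract}

\sect{1. Introduction}

A.~Selberg \cite{S1} showed in 1942 that the critical line carries a positive proportion of the zeros of the Riemann zeta-function. The proportion is now known to exceed $2/3$ \cite{AF}. For $L$-functions of degree two, Selberg's theorem was obtained by J.L.~Hafner \cite{Ha} and, for general level and character, by I.S.~Rezvyakova \cite{R1}.

An Euler product is not necessary for such a theorem. Selberg \cite{S2} treated linear combinations of Dirichlet $L$-functions, and for combinations of two functions Y.~Lamzouri \cite{La} has recently reached the proportion $31\%$. Rezvyakova \cite{R2}, \cite{R3} treated linear combinations of Hecke $L$-functions of an imaginary quadratic field, and hence the Epstein zeta-functions of integral binary forms. A conditional theorem of E.~Bombieri and D.~Hejhal \cite{BH} indicates that the true proportion in these cases is one.

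All these unconditional results concern degree one or two. The obstacle in higher degree is the mean-value estimate. At height $T$ a function of degree $d$ is represented by about $T^{d/2}$ terms, while integration over $[T,2T]$ separates only about $T$ of them. For $\zeta^3(s)$ the required estimate is the sixth moment problem. Accordingly, as is pointed out in \cite{R3}, Selberg's theorem is not known for any primitive $L$-function of degree three or more. In degree three it is known on average over a growing family of twists \cite{CKLT}.

In this work we prove Selberg's theorem in every even degree for the Epstein zeta-functions of binary forms over totally real fields. They make up a continuous family whose arithmetic members are linear combinations of Hecke $L$-functions of CM fields, the higher degree analogues of the functions in \cite{R2}, \cite{R3}. We show that almost every member has a positive proportion of its zeros on the critical line, with an absolute constant. The function is fixed, and the estimate holds at all large heights. As far as we know, these are the first Dirichlet series of degree greater than two for which this is proved, apart from series that inherit their zeros from a factor of lower degree. Our exceptional set has measure zero but is not specified. Thus we prove nothing about an individual arithmetic member, and the problem for primitive $L$-functions remains open.

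The scheme of the proof is given in \S3. It is the method of Hardy and Littlewood \cite{HL}, and it rests on three estimates (\ref{A})--(\ref{C}). The last two, proved in \S4, show that the zeta-function is often as large as its quadratic mean, so that no long mollifier is needed. The first is the mean-value estimate. In \S5 we bound its variance with respect to the form by the number of solutions of an additive problem with divisors, and in \S6 we solve this problem with a power saving.

Several ideas are borrowed. P.~Sarnak \cite{Sa} used the variance over the space of forms to study the values of almost every real binary form, and V.~Blomer \cite{Bl} studied the size of generic Epstein zeta-functions over $\mathbb Q$. The oscillation of Bessel functions was used by H.~Ki \cite{Ki} to study fourth moments of Maass forms. The averaging along a short horocycle in \S6 follows A.~Venkatesh \cite{V}. For $\K=\mathbb Q$ the mean square is $O(T\log^2T)$ for every form \cite{KKL}; the difficulty addressed here begins with quadratic fields.

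\sect{2. Definitions and statement of the main results}

Let $\K$ be a totally real field of degree $n$, with ring of integers $\OO$, unit group $U$, different $\fd$ and discriminant $D$. Let $\zeta_\K(s)=\sum r(m)m^{-s}$ be its Dedekind zeta-function and $\rho$ its residue at $s=1$. We regard $\K$ as a subset of $\R^n$ and multiply vectors coordinatewise. For $x\in\R^n$ put $\N x=\prod|x_j|$ and $e(x)=\exp(2\pi i\sum x_j)$. The norm of an ideal is also denoted by $\N$.

A positive definite binary form of determinant one over $\K\otimes\R$ is a collection of $n$ forms $|cz_j+d|^2/y_j$, where $z=x+iy\in\mathbb H^n$. For $\ell=(c:d)\in\mathbb P^1(\K)$ set
$$
\lambda_\ell(z)=\N(c\OO+d\fd)^{-2}\prod_{j=1}^n\frac{|c_jz_j+d_j|^2}{y_j}.
$$
The Epstein zeta-function is defined for $\operatorname{Re}s>1$ by
$$
\zeta(s,z)=\zeta_\K(2s)\sum_\ell\lambda_\ell(z)^{-s}
=\sum_\fc\N\fc^{2s}\sum_{\substack{(c,d)\in(\fc\oplus\fc\fd^{-1})/U\\ (c,d)\ne0}}\ \prod_{j=1}^n\frac{y_j^s}{|c_jz_j+d_j|^{2s}},
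$$
where $\fc$ runs over integral representatives of the ideal classes. For $\K=\mathbb Q$ this is half the classical Epstein zeta-function. Suppose that $z$ lies in a totally imaginary quadratic extension $E$ of $\K$ and that $\OO z+\fd^{-1}$ is a fractional ideal of $E$. Then, up to an exponential factor, $\zeta(s,z)$ is a linear combination of the Hecke $L$-functions of the ideal class group of $E$.

Put
$$
\Lambda(s,z)=\pi^{-ns}\Gamma(s)^n\zeta(s,z),\qquad \xi_\K(s)=D^{s/2}\pi^{-ns/2}\Gamma(s/2)^n\zeta_\K(s).
$$
Poisson summation in $d$ gives the classical Fourier expansion (compare \cite{Si})
\begin{equation}\label{four}
\begin{split}
\Lambda(s,z)={}&\xi_\K(2s)(D\N y)^s+\xi_\K(2-2s)(D\N y)^{1-s}\\
&+2^n\sqrt{D\N y}\sum_{0\ne\nu\in\OO}\ \sum_{\fa\fb=(\nu)}
\Big(\frac{\N\fb}{\N\fa}\Big)^{s-\frac12}e(\nu x)\prod_{j=1}^nK_{s-\frac12}(2\pi|\nu_j|y_j).
\end{split}
\end{equation}
Hence $\Lambda(s,z)=\Lambda(1-s,z)$, which is a functional equation of degree $2n$. The only pole of $\zeta(s,z)$ is at $s=1$, with residue $\kappa\zeta_\K(2)$, where
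$$
\kappa=\frac{\pi^n\rho\sqrt D}{2\zeta_\K(2)}.
$$
The function has polynomial growth in vertical strips, locally uniformly in $z$. By the Riemann--von Mangoldt formula for such series \cite{Le}, it has $\frac n\pi T\log T+O(T)$ zeros with $0<\operatorname{Im}s\le T$. The function
$$
Z(t)=(\cosh\pi t)^{n/2}\Lambda(\tfrac12+it,z)=e^{i\phi(t)}\zeta(\tfrac12+it,z),\qquad
\phi(t)=n\arg\big(\pi^{-it}\Gamma(\tfrac12+it)\big),
$$
is real for real $t$. Let $N_0(T,z)$ be the number of its zeros of odd order in $(0,T]$.

\begin{theorem}\label{t1}
There is an absolute constant $c_0>0$ with the following property. For every totally real field $\K$ of degree $n$ and almost every $z\in\mathbb H^n$,
$$
N_0(T,z)\ge c_0\,\frac n\pi\,T\log T\qquad\text{for all }T\ge T_0(\K,z).
$$
Thus a proportion at least $c_0$ of the zeros of $\zeta(s,z)$ lie on the critical line.
\end{theorem}

\begin{theorem}\label{t2}
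For every totally real field $\K$ of degree $n$ and almost every $z\in\mathbb H^n$,
$$
\int_0^T|\zeta(\tfrac12+it,z)|^2dt\sim 2n\kappa\Big(\sum_{m\ge1}\frac{r(m)^2}{m^2}\Big)T\log T .
$$
\end{theorem}

\sect{3. The scheme of the proof}

From now on $T$ is large, $X=T^n$, $L=\log X$, and $z$ lies in a fixed compact set $\mathcal B\subset\mathbb H^n$. Implied constants may depend on $\K$, on $\mathcal B$, and on any fixed parameters and functions. A quantity is \emph{negligible} if it is $O(T^{-C})$ for every $C$. For a fixed non-negative $w\in C_c^\infty(0,\infty)$ with integral one, write
$$
\langle f\rangle=\frac1T\int w(t/T)f(t)\,dt .
$$
An estimate holds \emph{for most $z$} if it holds outside a subset of $\mathcal B$ of measure $O(T^{-\gamma})$ for some $\gamma>0$. For an error term $o(L^a)$ this means that, for each $\eps>0$, the error is at most $\eps L^a$ for most $z$. By the Borel--Cantelli lemma, such an estimate holds for almost every $z$ as $T\to\infty$ through the powers of two.

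Fix a positive integer $q$. Put $\vartheta=1/200$, $\lambda_\ell^0=\lambda_\ell(i,\dots,i)$, and
$$
M(t)=\prod_{\mathfrak p\mid q}(1-\N\mathfrak p^{-1-2it}),\quad
\mathfrak S_q=\sum_{(m,q)=1}\frac{r(m)^2}{m^2},\quad
Y(t)=\sum_{\lambda^0_\ell\le X^\vartheta}\lambda_\ell(z)^{-\frac12-it}.
$$
We shall prove that, for any fixed $w$, $q$ and $J\ge1$, the following estimates hold for most $z$:
\begin{align}
\Big\langle|M(t)|^2\Big(\sum_{0\le a<J}Z(t+\pi a/L)\Big)^2\Big\rangle&=2\kappa\mathfrak S_qJL+o(L),\label{A}\\
\big\langle M(t)\zeta(\tfrac12+it,z)\overline{Y(t)}\big\rangle&=\kappa\vartheta L+o(L),\label{B}\\
\big\langle|Y(t)|^4\big\rangle&\le2(\kappa\vartheta L)^2+o(L^2).\label{C}
\end{align}

Theorem \ref{t2} follows from (\ref{A}) with $q=J=1$. Indeed, countably many weights $w$ give, for almost every $z$, the asymptotic formula for the integral of $Z^2$ over $[2^k,2^kb]$ for every rational $b\in(1,2]$. It remains to sum over $k$ and to use monotonicity in $b$.

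To deduce Theorem \ref{t1}, choose $q$ with $\mathfrak S_q\le2$, and choose $w\le2$ supported in $[1,2]$. Put
$$
F_a(t)=(2\kappa L)^{-1/2}|M(t)|\,Z(t+\pi a/L),\qquad 0\le a<J.
$$
All the following statements hold for most $z$. By (\ref{A}) we have $\langle F_0^2\rangle\le2+o(1)$ and $\langle(\sum F_a)^2\rangle\le2J+o(1)$. By (\ref{B}) and H\"older's inequality,
$$
\kappa\vartheta L+o(L)\le(2\kappa L)^{1/2}\langle|F_0|\rangle^{1/2}\langle F_0^2\rangle^{1/4}\langle|Y|^4\rangle^{1/4},
$$
so that (\ref{C}) gives $\langle|F_0|\rangle\ge\vartheta/4+o(1)$. A shift by $\pi a/L$ changes $w(t/T)$ and $|M(t)|$ by $O(1/L)$, and $\int_{T/2}^{3T}Z^2\,dt\ll TL$ by (\ref{A}). Hence the two bounds for $F_0$ hold for every $F_a$.

Let $\mathcal E$ be the set of $t\in[T,2T]$ for which the numbers $F_a(t)$ take both signs. Outside $\mathcal E$ we have $\sum|F_a|=|\sum F_a|$. By Cauchy's inequality,
$$
J\vartheta/4\le\sqrt{2J}+J\sqrt{2\langle1_{\mathcal E}\rangle}+o(1).
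$$
Taking $J=128\vartheta^{-2}$, we get $\langle1_{\mathcal E}\rangle\ge1/J+o(1)$. Thus $\mathcal E$ has measure at least $T/(3J)$. For $t\in\mathcal E$ the interval $(t,t+\pi J/L)$ contains a zero of $Z$ of odd order. Therefore $[T,2T+1]$ contains at least $TL/(3\pi J^2)$ such zeros. For almost every $z$ this is true for all large powers of two $T$. Since $J$ is absolute and $L=n\log T$, Theorem \ref{t1} follows.

\sect{4. Short Dirichlet polynomials and the proof of (\ref{B}) and (\ref{C})}

We have $\lambda_\ell(z)\asymp\lambda_\ell^0$, and the functions $\log\lambda_\ell(z)$ are uniformly Lipschitz on $\mathcal B$. The Wiener--Ikehara theorem therefore gives, uniformly on $\mathcal B$,
\begin{equation}\label{count}
\sum_{\lambda_\ell^0\le u}1\ll u,\qquad\sum_{\lambda_\ell^0\le u}\frac1{\lambda_\ell(z)}\sim\kappa\log u\qquad(u\to\infty).
\end{equation}
Write $\mu=\N\fa^2\lambda_\ell(z)$. By Mellin inversion and polynomial growth, for any $C$, any sufficiently large $C'$ and $t\asymp T$,
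\begin{equation}\label{long}
M(t)\zeta(\tfrac12+it,z)=\sum_{(\fa,q)=1}\sum_\ell\mu^{-\frac12-it}\exp(-\mu T^{-C'})+O(T^{-C}).
\end{equation}
For large $n$ even $Y$ has more than $T$ terms. We separate them by integrating over $z$, which gives a saving at each of the $n$ places.

\begin{lemma}\label{l1}
Let $\ell_1,\dots,\ell_k$, $k\le8$, be distinct points with $\lambda^0_{\ell_a}\ll X^\vartheta$, and let $\ell_1\ne(0:1)$. Let $s_1,\dots,s_k$ have bounded real parts and imaginary parts $\tau_1,\dots,\tau_k$. Let $\chi(z)=\prod\chi_j(z_j)$ with fixed $\chi_j\in C_c^\infty(\mathbb H)$. Then
$$
\int\chi(z)\prod_{a=1}^k\big(\lambda_{\ell_a}(z)/\lambda^0_{\ell_a}\big)^{s_a}dx\,dy\ll\big(|\tau_1|^nX^{-16\vartheta}\big)^{-1/30}.
$$
\end{lemma}

\begin{proof}
The integral is a product over the places. At one place, represent $\ell_a$ by a real unit vector $(c_a,d_a)$, fix $y$, and put $P_a(x)=(c_ax+d_a)^2+c_a^2y^2$. In the range of integration $P_a\asymp1$, and the $x$-derivative of the phase is
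$$
\sum_a\tau_a\frac{P_a'}{P_a}=\frac{P}{P_1\cdots P_k},\qquad\deg P\le2k-1\le15 .
$$
Put $\delta_a=|c_1d_a-c_ad_1|$. At the root $x_*=-d_1/c_1-iy$ of $P_1$ we have $|P_1'(x_*)|=2c_1^2y$, and $|P_a(x_*)|\ge\delta_a^2/c_1^2$ for $a>1$. Since $|x_*|\ll1/|c_1|$, the largest coefficient of $P$ is
$$
\gg\Delta:=|\tau_1||c_1|^3\prod_{a>1}\delta_a^2 .
$$
By the Remez inequality, the part of the range where $|P|\le\Delta^{1/2}$ has measure $O(\Delta^{-1/30})$. The rest consists of $O(1)$ intervals on which the derivative of the phase is monotonic and $\gg\Delta^{1/2}$ in modulus. So the integral at this place is $O(\Delta^{-1/30})$; for $\Delta\le1$ this is trivial.

If $(c:d)\ne(c':d')$, then $cd'-c'd$ is a non-zero element of $(c\OO+d\fd)(c'\OO+d'\fd)\fd^{-1}$. It follows that the product of $\delta_a$ over the places is $\gg(\lambda^0_{\ell_1}\lambda^0_{\ell_a})^{-1/2}\gg X^{-\vartheta}$. Comparing $\ell_1$ with $(0:1)$, we see that the product of $|c_1|$ is $\gg X^{-\vartheta/2}$. Hence the product of the numbers $\Delta$ is $\gg|\tau_1|^nX^{-16\vartheta}$.
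\end{proof}

\begin{lemma}\label{l2}
Let $k=1$ or $2$, and let
$$
R(z)=\sum\Big\langle c_{\ell_1,\dots,\ell_{2k}}(t)\prod_{a\le k}\lambda_{\ell_a}(z)^{-\frac12-it}\prod_{a>k}\lambda_{\ell_a}(z)^{-\frac12+it}\Big\rangle .
$$
Here the sum is over points with $\lambda^0_{\ell_a}\ll X^\vartheta$ such that $(\ell_{k+1},\dots,\ell_{2k})$ is not a permutation of $(\ell_1,\dots,\ell_k)$, and the coefficients are $O(L^2)$ and independent of $z$. Then $|R(z)|\le1$ for most $z$.
\end{lemma}

\begin{proof}
Take $\chi\ge1_{\mathcal B}$ as in Lemma \ref{l1} and expand $\int\chi|R|^2$. We get an average over $t,t'$ of a sum over $4k$-tuples of points, each of weight $\prod(\lambda^0_{\ell_a})^{-1/2}$. By (\ref{count}) the total weight is $O(X^{4\vartheta})$.

If some point other than $(0:1)$ occurs exactly once in the tuple, Lemma \ref{l1} applies with $|\tau_1|\asymp T$. These tuples contribute $\ll L^4X^{4\vartheta-(1-16\vartheta)/30}\ll X^{-1/100}$.

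The other tuples have total weight $O(L^4)$. In each of them at least two points occur a different number of times in $(\ell_1,\dots,\ell_k)$ and in $(\ell_{k+1},\dots,\ell_{2k})$. Choose such a point other than $(0:1)$. The imaginary part of its total exponent is $at+a't'$ with integers $a\ne0$ and $a'$. This exceeds $T^{1/2}$ in modulus except for a proportion $O(T^{-1/2})$ of the pairs $t,t'$. So Lemma \ref{l1} again saves a power of $T$. Chebyshev's inequality completes the proof.
\end{proof}

Estimate (\ref{C}) is immediate from Lemma \ref{l2} with $k=2$ and from (\ref{count}). To get (\ref{B}), multiply (\ref{long}) by $\overline Y$ and average. The terms in which $\N\fa^2\lambda_\ell^0$ exceeds a large multiple of $X^\vartheta$ are negligible. In the others the exponential factor may be dropped. The terms with two different points contribute $O(1)$ by Lemma \ref{l2}. Those with equal points are negligible unless $\fa=\OO$, and (\ref{count}) gives (\ref{B}).

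The same argument shows that, for fixed $0<\beta<\vartheta/3$ and most $z$,
\begin{equation}\label{short}
\langle|S_\beta|^2\rangle\le3\kappa\mathfrak S_1\beta L+o(L),\qquad
S_\beta(t)=\sum_{\N\fa^2\lambda_\ell^0\le X^{3\beta}}\mu^{-\frac12-it}.
\end{equation}

\sect{5. The proof of the mean-value estimate (\ref{A})}

We use the divisor bound and three standard facts. Boxes have sides parallel to the axes.
\begin{itemize}
\item[(a)] The number of ideals of norm at most $u$ is $\rho u+O(u^{1-1/n})$.
\item[(b)] A box of volume $\mathcal V$ contains $O(1+\mathcal V/\N\fl)$ points of a coset of an ideal $\fl$.
\item[(c)] A non-zero vector of the lattice dual to $\fl$ has length $\gg\N\fl^{-1/n}$.
\end{itemize}
Both (b) and (c) hold because the norm of a non-zero element of a fractional ideal is at least the norm of the ideal.

Fix $0<\beta<\vartheta/3$. We write $p$ for a triple $(\nu,\fa,\fb)$ with $0\ne\nu\in\OO$ and $\fa\fb=(\nu)$, and put $\omega=\omega(p)=\log(\N\fb/\N\fa)$. For a fixed $C_0$, let $\mathcal P$ be the set of triples with
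$$
T^{9/10}\le|\nu_j|\le C_0T\quad(1\le j\le n),\qquad\N\fa,\ \N\fb\ge X^{\beta/3}.
$$
Call $(p_1,p_2,p_3,p_4)\in\mathcal P^4$ \emph{admissible} if, in the obvious notation,
$$
\nu_1-\nu_2-\nu_3+\nu_4=0,\qquad|\omega_1-\omega_2-\omega_3+\omega_4|\le T^{-1/2}.
$$
The coordinates of $\nu_a$ are written $\nu_{a,j}$. To a quadruple we attach the numbers
$$
h=\nu_1-\nu_2,\qquad k=\nu_1-\nu_3,\qquad m=\nu_1+\nu_4 .
$$
The arithmetic input is the following lemma, which is proved in \S6.

\begin{lemma}\label{l3}
There is $\sigma=\sigma(\K,\beta)\in(0,\beta)$ such that the number of admissible quadruples with $hkm\ne0$ and
$$
|k_j|\min(|h_j|,|m_j|)\le T^{1+\sigma}\qquad(1\le j\le n)
$$
is $O(X^2T^{-\sigma})$.
\end{lemma}

We fix this $\sigma$, and then fix $\delta>0$ sufficiently small in terms of $\sigma$ and $n$.

\medskip
\noindent{\it An approximation to $Z$.} Put $\mathcal K(t,u)=(\cosh\pi t)^{1/2}K_{it}(u)$ and
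$$
\psi(t,u)=t\operatorname{arccosh}(t/u)-\sqrt{t^2-u^2}.
$$
The uniform asymptotics of the Bessel function \cite{Ba}, \cite{BST} give, for $0<u\le t-t^{1/3}$,
$$
\mathcal K(t,u)=\frac{\sqrt\pi}{(t^2-u^2)^{1/4}}\Big(\cos\big(\psi(t,u)-\tfrac\pi4\big)+O\Big(\frac{t^2}{(t^2-u^2)^{3/2}}\Big)\Big).
$$
Moreover $\mathcal K\ll t^{-1/3}$ for $|u-t|\le t^{1/3}$, and $\mathcal K\ll(u^2-t^2)^{-1/4}\exp(-c(u-t)^{3/2}u^{-1/2})$ for larger $u$, with some $c>0$.

Let $0\le\chi_\delta\le1$ be supported in $[T^{-\delta},1-T^{-\delta}]$ and equal to $1$ on $[2T^{-\delta},1-2T^{-\delta}]$, with $\chi_\delta^{(a)}\ll T^{a\delta}$. For $\eta\in\{\pm1\}^n$ and $u_j=2\pi|\nu_j|y_j$ put
$$
\Psi_\eta(t,\nu,y)=\sum_j\eta_j\psi(t,u_j),\qquad
W_\eta(t,\nu,y)=\sqrt D\prod_j\frac{e^{-\pi i\eta_j/4}\sqrt{\pi y_j}\,\chi_\delta(u_j/t)}{(t^2-u_j^2)^{1/4}} .
$$
Then $W_\eta\ll X^{-1/2}T^{n\delta/4}$. For $g\in C_c^\infty(\R)$, written as $g(v)=\int\tilde g(u)e^{iuv}du$, define
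$$
Z_g(t)=\int Z(t+u/L)\tilde g(u)\,du,\qquad
Z_g^*(t)=\sum_{\eta,p}g\Big(\frac{\omega+\partial_t\Psi_\eta}L\Big)W_\eta\,e^{i(t\omega+\Psi_\eta)}e(\nu x).
$$
Let $Z^*$ be the last sum with $g$ replaced by $1$. We claim that, for most $z$,
\begin{equation}\label{approx}
\langle|Z-Z^*|^2\rangle\ll1,\qquad\langle|Z_g-Z_g^*|^2\rangle\ll1 .
\end{equation}

The first two terms of (\ref{four}) contribute $O(|\zeta_\K(1+2it)|)$ to $Z$. This has bounded mean square, by the analogue of (\ref{long}) and the mean-value theorem for Dirichlet polynomials. For the other terms, divide $u>0$ into unit intervals. The sum of the suprema of $\mathcal K^2$ over these intervals is $O(1)$. The same sum for the difference between $\mathcal K$ and $\chi_\delta(u/t)$ times its main term is $O(T^{-\delta/2})$. A unit cube contains $O(1)$ points of $\OO$. By Parseval's identity on $\R^n/\fd^{-1}$, the rest of $Z-Z^*$ therefore has mean square $O(T^{\eps-\delta/2})$ in $x$, uniformly in $y$ and $t\asymp T$. This proves the first estimate.

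In $Z_g$ we may restrict the integral to $|u|\le T^\delta$, and then replace $Z$ by $Z^*$ by Minkowski's inequality. A shift of $t$ by $|v|\le T^\delta$ multiplies $W_\eta e^{i\Psi_\eta}$ by $e^{iv\partial_t\Psi_\eta}$, up to an error $O(X^{-1/2}T^{-1/2})$. Parseval's identity now gives the second estimate.

\medskip
\noindent{\it Removal of the extreme frequencies.} We have
$$
|\omega|\le\log\N\nu,\qquad|\partial_t\Psi_\eta|\le\sum_j\log(2t/u_j)=L-\log\N\nu+O(1).
$$
Hence $Z_g^*=Z^*$ whenever $g=1$ on $[-1-\beta,1+\beta]$. On the other hand, if $g$ is supported in $[-1+\beta,1-\beta]$, only triples from $\mathcal P$ occur in $Z_g^*$. Indeed $|\nu_j|\gg T^{1-\delta}$, and so
$$
2\log\min(\N\fa,\N\fb)=\log\N\nu-|\omega|\ge(\beta-2\delta)L+O(1).
$$
For such $g$ we shall prove that, for most $z$,
\begin{equation}\label{main}
\langle|MZ_g^*|^2\rangle=\kappa\mathfrak S_qL\int|g|^2+o(L).
\end{equation}

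Let us first deduce (\ref{A}). Take a smooth $0\le g_1\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $g_\pm(v)=g_1((\pm v-1)/\beta)$. Let $g_0=1-g_+-g_-$ on $[-1,1]$ and $g_0=0$ elsewhere. Since $Z$ is real, (\ref{approx}) shows that $Z-Z_{g_0}-2\operatorname{Re}Z_{g_+}$ has bounded mean square for most $z$.

Insert (\ref{long}), with $q=1$, into $Z_{g_+}$. For $|v|\le T^\delta$, the function $\exp i(\phi(t+v)-\phi(t)-v\phi'(t))$ can be approximated by a Taylor polynomial within any prescribed power of $T$. Each monomial produces a derivative of $g_+$ at $(\phi'(t)-\log\mu)/L$. As $\phi'(t)=L+O(1)$, this vanishes for all terms that do not belong to $S_\beta$. Thus $Z$ may be replaced by $e^{i\phi}S_\beta$ in $Z_{g_+}$. The integral of $|\tilde g_+|$ does not depend on $\beta$. So (\ref{short}) gives $\langle|Z_{g_+}|^2\rangle\ll\beta L$ for large $T$ and most $z$, with a constant independent of $\beta$.

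Finally, $\sum_{a<J}Z_{g_0}(t+\pi a/L)=Z_{fg_0}(t)$, where $f(v)=\sum_{a<J}e^{\pi iav}$ and $\int_{-1}^1|f|^2=2J$. Hence (\ref{main}) implies (\ref{A}) with the error $O(\beta^{1/2}L)$. Since $\beta$ is arbitrary, (\ref{A}) follows.

To prove (\ref{main}), write $|M(t)|^2=\sum c(\omega_0)e^{i\omega_0t}$. This is a finite sum in which each $e^{\omega_0/2}$ is rational. Expand $|Z_g^*|^2$ as a sum over $(\eta,p_1)$ and $(\eta',p_2)$. The terms with $\eta=\eta'$ and $\nu_1=\nu_2$ will be called diagonal.

\medskip
\noindent{\it The diagonal terms.} Write $\fa_1=\fg\fe$, $\fa_2=\fg\fe'$ with $(\fe,\fe')=1$, and $(\nu)=\fg\fg'\fe\fe'$. The average over $t$ is negligible unless
$$
|\omega_0-2\log(\N\fe/\N\fe')|\le T^{-1/2}.
$$
A given pair $\fe,\fe'$ contributes $O(T^{n\delta}/\N(\fe\fe'))$. By (a), the pairs with $\N\fe>T^{1/10}$ therefore contribute $O(LT^{n\delta-1/(10n)})=o(1)$. For the other pairs the inequality forces $\omega_0=2\log(\N\fe/\N\fe')$.

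By Poisson summation and (c), uniformly for $\N\fl\le X^{3/4}$,
$$
\sum_\eta\sum_{\nu\in\fl}|W_\eta|^2=(1+o(1))\frac{\pi^n\sqrt D}{\N\fl}.
$$
The same argument with a smooth cut-off shows that the $\nu$ with some $|\nu_j|\le T/L$ contribute $o(1/\N\fl)$. For the remaining $\nu$, both $\partial_t\Psi_\eta$ and $L-\log\N\nu$ are $O(\log L)$. Apply this with $\fl$ equal to $\fe\fe'$ times whichever of $\fg,\fg'$ has the smaller norm; that norm is $O(X^{1/2})$. We find that the contribution of $\fe,\fe'$ is $O(L/\N(\fe\fe'))$ uniformly. For fixed $\fe,\fe'$ it is $c(\omega_0)$ times
$$
\frac{\pi^n\sqrt D}{\N(\fe\fe')}\sum_\pm\sum_{\N\fg\le X^{1/2}}\frac1{\N\fg}
\Big|g\Big(\pm\Big(1-\frac{2\log\N\fg}L\Big)\Big)\Big|^2+o(L)
=\frac{\kappa\zeta_\K(2)L}{\N(\fe\fe')}\int|g|^2+o(L).
$$
We sum over the pairs by dominated convergence. The factor $\zeta_\K(2)$ removes the condition $(\fe,\fe')=1$. The resulting series is the constant term of $|M(t)\sum\N\fe^{-1-2it}|^2$, which is $\mathfrak S_q$. So the diagonal terms give the main term of (\ref{main}), for every $z\in\mathcal B$.

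\medskip
\noindent{\it The non-diagonal terms.} Fix $\eta,\eta',\omega_0$. Let $G(t,z)$ be the sum of the corresponding non-diagonal terms, multiplied by $w(t/T)$. Put $H=T^{\sigma/2}$ and $G_H(t,z)=\int w(v)G(t+Hv,z)\,dv$. The functions $G$ and $G_H$ have the same integral over $t$. By the inequalities of Cauchy and Chebyshev it suffices to prove that
\begin{equation}\label{var}
\frac1T\int\!\!\int\chi(y)\int_{\R^n/\fd^{-1}}|G_H(t,z)|^2dx\,dy\,dt\ll T^{-\sigma/5}
\end{equation}
for a fixed non-negative $\chi\in C_c^\infty((0,\infty)^n)$.

Put $\Psi_{12}=\Psi_\eta(t,\nu_1,y)-\Psi_{\eta'}(t,\nu_2,y)$. We can write
$$
G_H=\sum_{p_1,p_2}W_{12}(t,y)\exp\big(it(\omega_0+\omega_1-\omega_2)+i\Psi_{12}\big)\,e((\nu_1-\nu_2)x),
$$
where $W_{12}$ is an integral over $v$ that includes the increment of the phase. Since $\partial_t\psi=\operatorname{arccosh}(t/u)$, we have $W_{12}\ll X^{-1}T^{n\delta/2}$, and each differentiation in $y_j$ or in $t$ multiplies this bound by $O(HT^\delta)$ or $O(HT^{\delta-1})$ respectively. Integration by parts in $v$ shows that $W_{12}$ is negligible unless
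\begin{equation}\label{slab}
|\omega_0+\omega_1-\omega_2+\partial_t\Psi_{12}|\le H^{-1/2}.
\end{equation}

Expand the square in (\ref{var}). The integral over $x$ leaves the quadruples with $\nu_1-\nu_2=\nu_3-\nu_4$. Put $l_j=h_j$ if $\eta_j=\eta_j'$, and $l_j=m_j$ otherwise. The function $f(v)=\psi(t,2\pi|v|y_j)$ is even. In both cases, therefore, the part of $\Psi_{12}-\Psi_{34}$ that belongs to the place $j$ is $\eta_j$ times the second difference
$$
\Phi_j=f(v)-f(v-k_j)-f(v-l_j)+f(v-k_j-l_j),\qquad v=\nu_{1,j}.
$$
The derivative $\partial f/\partial y_j=-y_j^{-1}\sqrt{t^2-4\pi^2v^2y_j^2}$ is smooth at $v=0$. Its second derivative in $v$ is
$$
4\pi^2y_jt^2(t^2-4\pi^2v^2y_j^2)^{-3/2}\gg1/T .
$$
Each further differentiation in $y_j$ multiplies this by $O(T^\delta)$. Hence $|\partial\Phi_j/\partial y_j|\gg|k_jl_j|/T$, and repeated integration by parts in $y_j$ shows that the quadruple is negligible unless
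\begin{equation}\label{kl}
|k_jl_j|\le TH^2=T^{1+\sigma}\qquad(1\le j\le n).
\end{equation}

Suppose that (\ref{kl}) holds. The function $\partial_tf+\log|v|$ is smooth at $v=0$, with second derivative $O(T^{2\delta-2})$. The second difference of $\log|v|$ is
$$
\log\Big|1-\frac{k_jl_j}{(v-k_j)(v-l_j)}\Big|\ll H^2T^{2\delta-1}.
$$
Thus $\partial_t\Phi_j\ll H^3/T$, and likewise $\partial_t^a\Phi_j\ll(H^3/T)^a$ for all $a\ge1$. Integration by parts in $t$ now shows that the quadruple is negligible unless it is admissible.

Each remaining quadruple contributes $O(X^{-2}T^{n\delta})$ to (\ref{var}). By Lemma \ref{l3}, those with $hkm\ne0$ contribute $O(T^{n\delta-\sigma})$ in all.

The case $h=0$ occurs only if $\eta_j\ne\eta_j'$ for some $j$. Then (\ref{kl}) reads $|\nu_{1,j}^2-\nu_{3,j}^2|\le T^{1+\sigma}$, and by (b) there are $O(X^2T^{-1/2})$ such quadruples.

If $k=0$ or $m=0$, then $p_1,p_2$ determine $p_3,p_4$ up to $O(T^\eps)$ choices. Fix $t,y,p_2$, and divide the range of $\nu_1$ into cubes of side $T^{3/4}$. Within a cube, $\log\N\nu_1$ and $\partial_t\Psi_{12}$ vary by $O(T^{\delta-1/4})$. So (\ref{slab}) confines $\log\min(\N\fa_1,\N\fb_1)$ to two intervals of length $O(H^{-1/2})$. By (a) and (b), there are $O(X(H^{-1/2}+T^{-\beta/3}))$ possible $p_1$ in all the cubes together. These quadruples contribute $O(T^{n\delta+\eps-\sigma/4})$. This proves (\ref{var}), and hence (\ref{A}).

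\sect{6. The additive problem with divisors}

It remains to prove Lemma \ref{l3}. We begin with an elementary estimate.

\begin{lemma}\label{l4}
Let $0\ne h\in\OO$ with all $h_j\ll T$, and let $A_1,A_2\gg X^{\beta/3}$. Consider the triples $(\nu,\fa_1,\fa_2)$ such that $\nu$ lies in a given box of volume $\mathcal V$,
$$
\fa_1\mid\nu,\qquad\fa_2\mid\nu+h,\qquad\N\fa_1\asymp A_1,\qquad\N\fa_2\asymp A_2,
$$
and $\log(\N\fa_1/\N\fa_2)$ lies in a given interval of length $O(T^{-1/2})$. Their number is $O((\mathcal V+A_1A_2)T^{\eps-\beta/3})$.
\end{lemma}

\begin{proof}
The ideal $\fg=(\fa_1,\fa_2)$ divides $h$. For given $\fg$, by (a), the number of pairs $\fa_1,\fa_2$ is
$$
\ll\frac{A_1A_2}{\N\fg^2}\Big(T^{-1/2}+\Big(\frac{\N\fg}{A_1}\Big)^{1/n}\Big)\ll\frac{A_1A_2}{\N\fg}T^{-\beta/3}.
$$
By (b), each pair admits $O(1+\mathcal V\,\N\fg/(A_1A_2))$ values of $\nu$.
\end{proof}

We also need the following form of Cauchy's inequality. Prescribe a tolerance in each coordinate of a Euclidean space, zero being allowed. For two finite families $\mathcal X,\mathcal Y$ of points, let $[\mathcal X,\mathcal Y]$ be the number of pairs in $\mathcal X\times\mathcal Y$ that agree within these tolerances. Then
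\begin{equation}\label{cs}
[\mathcal X,\mathcal Y]^2\ll[\mathcal X,\mathcal X]\,[\mathcal Y,\mathcal Y].
\end{equation}
To see this, tile the space by boxes whose sides are the tolerances. Points in the same box agree, and points that agree lie in the same or in adjacent boxes.

For $Q,R\in\R^n$ let $\mathcal N(Q,R)$ be the number of admissible quadruples with $|k_j|\le Q_j$ and $|h_j|\le R_j$ for all $j$. It is symmetric in $Q$ and $R$. The next lemma improves on its trivial bound by a power of $T$.

\begin{lemma}\label{l5}
There is $\upsilon_0=\upsilon_0(\K,\beta)>0$ with the following property. Let $0<\upsilon\le\upsilon_0$, $V=T^\upsilon$ and $0\le\sigma\le1/10$. Suppose that
$$
1\le Q_j,R_j\ll T,\qquad Q_jR_j\ll T^{1+\sigma},\qquad\min_jQ_j\ll T/V,\qquad\min_jR_j\ll T/V .
$$
Then $\mathcal N(Q,R)\ll X^2T^{n\sigma+\eps}V^{-1/2}$.
\end{lemma}

\begin{proof}
We take $\upsilon_0\le\beta/(18n)$, and we may assume $\N R\le\N Q$. Divide $\mathcal P$ into $O(L)$ parts according to which of $\fa,\fb$ has the smaller norm, the class of that ideal, and the dyadic size of its norm. Suppose that each $p_a$ is restricted to one part. Apply (\ref{cs}) to the two families
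\begin{equation}\label{fam}
(\nu_1-\nu_3,\ \nu_1,\ \omega_1-\omega_3),\qquad(\nu_2-\nu_4,\ \nu_2,\ \omega_2-\omega_4),
\end{equation}
whose first entries are restricted to $|k_j|\le Q_j$, with the tolerances $(0,R,T^{-1/2})$. Then apply it in the same way to the pairs $(p_1,p_2)$ and $(p_3,p_4)$. This reduces the problem, at the cost of $L^4$, to quadruples lying in a single part.

Interchanging $\fa$ and $\fb$ if necessary, we may suppose that $\fa$ has the smaller norm. By Dirichlet's unit theorem, the triples in our part can be written as
$$
\fa=a\fc^{-1},\quad\nu=ab,\quad a\in\fc,\quad b\in\fc^{-1},\quad|a_j|\asymp A,\quad b_j\ll B:=T/A,
$$
where $\fc$ is one of the class representatives and $T^{\beta/3}\ll A\ll T^{1/2}$. Since $\nu_1\nu_4-\nu_2\nu_3=-hk$, admissibility implies
\begin{equation}\label{ratio}
\log\frac{\N\fa_1\N\fa_4}{\N\fa_2\N\fa_3}\ll T^{-1/2}.
\end{equation}

\smallskip
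\noindent{\it Small divisors.} Suppose that $A^{2n}\le V^{5n}\N Q$. There are $O(XT^\eps\N Q)=O(X^2T^\eps/V)$ quadruples with $h=0$. For $h\ne0$ choose $p_1,p_2$ in $O(XT^\eps\N R)$ ways. Then $\nu_4$ lies in a box of volume $O(\N Q)$. By (\ref{ratio}) and Lemma \ref{l4} there are $O(V^{5n}T^{\eps-\beta/3}\N Q)$ choices of $p_3,p_4$. As $V^{5n}T^{-\beta/3}\le V^{-1}$, this suffices. From now on $A^{2n}>V^{5n}\N R$.

\smallskip
\noindent{\it Reduction to long sums.} Choose fixed non-negative functions $w_1,w_2$ on $\R^n$, even in each variable. Let $w_1$ be smooth with compact support in $(\R\setminus\{0\})^n$, and let $w_2$ be a Schwartz function whose Fourier transform $\hat w_2$ has compact support. We require $w_1(a/A)\ge1$ and $w_2(b/B)\ge1$ in the above ranges, and $w_2\ge1$ on $[-1,1]^n$. For real $t$ put $f(0)=0$ and
$$
f(\nu)=\sum_{ab=\nu}w_1(a/A)w_2(b/B)\,\N a^{it}\qquad(\nu\ne0).
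$$
Then $f(\nu)\ll T^\eps(1+|\nu|/T)^{-C}$ for every $C$. Let
$$
\mathcal U(k,h)=\sum_\nu f(\nu)\overline{f(\nu+h)f(\nu+k)}f(\nu+h+k),\qquad
\Delta(h)=\prod_j\max\Big(0,1-\frac{|h_j|}{2R_j}\Big).
$$
By (\ref{ratio}) and the positivity of the Fej\'er kernel, the number of our quadruples is
$$
\ll\frac1V\int_{-V}^V\Big(1-\frac{|t|}V\Big)\sum_{|k_j|\le Q_j}\sum_h\Delta(h)\,\mathcal U(k,h)\,dt .
$$
The range $|t|\le V^{1/2}$ contributes $O(X^2T^{n\sigma+\eps}V^{-1/2})$ trivially. Fix $V^{1/2}\le|t|\le V$.

Since $\Delta$ is positive definite, the sum over $h$ is non-negative for each $k$. We may therefore replace the condition on $k$ by the larger weight $w_2(k/Q')$, where $Q_j'=\max(Q_j,T/V)$. The terms with $h=0$ then contribute $O(XT^\eps\N Q')=O(X^2T^\eps/V)$. For the other terms, Fourier inversion gives
$$
\sum_kw_2(k/Q')\,\mathcal U(k,h)=\int\hat w_2(\xi)\,|\mathcal A(\xi/Q',h)|^2d\xi,\qquad
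\mathcal A(\theta,h)=\sum_\nu f(\nu+h)\overline{f(\nu)}e(\theta\nu).
$$
So it is enough to prove that, uniformly for $|\theta|\ll V/T$,
\begin{equation}\label{corr}
\sum_{\substack{h\ne0\\|h_j|\le2R_j}}|\mathcal A(\theta,h)|^2\ll X^2T^\eps/V .
\end{equation}

We shall use the following observation. If $\fe$ is an integral ideal with $\N\fe\le A^nV^{-2n}$, and all derivatives of $\varphi$ are $O(1)$ on the support of $w_1$, then
\begin{equation}\label{P}
\sum_{a\in\fe}w_1(a/A)\varphi(a/A)\,\N a^{it}\quad\text{is negligible.}
\end{equation}
Indeed, after Poisson summation the zero frequency is negligible because $|t|\ge V^{1/2}$. The other frequencies $\xi$ satisfy $A|\xi|\gg V^2\ge V|t|$ by (c). In particular, the terms with $b=0$ may be restored to $f$.

\smallskip
\noindent{\it Unequal divisors.} Suppose that $B\ge AV^2$. Expand $\mathcal A(\theta,h)$ as a sum over $a,a'$, with the corresponding ideals $\fa,\fa'$, and put $\fg=(\fa,\fa')$. The sum over $\nu$ is empty unless $\fg\mid h$, and then it runs over a coset of $\fa\cap\fa'$. Its summand
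$$
w_2\Big(\frac{\nu+h}{aB}\Big)w_2\Big(\frac\nu{a'B}\Big)e(\theta\nu)
$$
has Fourier transform supported within $O(V/T)$ of the origin. By (c), the non-zero dual vectors have length $\gg A^{-2}\ge V^2/T$. Hence the sum equals the integral multiplied by $1_{\fg\mid h}\N\fg/(\sqrt D\,\N\fa\,\N\fa')$. By M\"obius inversion,
$$
1_{\fg\mid h}\N\fg=\sum_{\fe\mid\fg}c_\fe(h),\qquad\text{where}\quad|c_\fe(h)|\le\sum_{\fl\mid(\fe,h)}\N\fl .
$$
For fixed $\fe$, the sums over $a,a'\in\fe\fc$ separate under the integral. Each is $O(1/\N\fe)$ and decays rapidly in $|\nu|/T$. By (\ref{P}), each is negligible unless $\N\fe\gg A^nV^{-2n}$. Therefore, for $h\ne0$,
$$
\mathcal A(\theta,h)\ll1+X\sum_{\N\fe\gg A^nV^{-2n}}\frac{|c_\fe(h)|}{\N\fe^2}\ll XT^\eps V^{2n}A^{-n}.
$$
There are $O(\N R)$ values of $h$, and $A^{2n}>V^{5n}\N R$. This gives (\ref{corr}).

\smallskip
\noindent{\it Nearly equal divisors.} Suppose that $B<AV^2$, so that $1\ll\lambda:=T^{1/2}/A\le V$. Let $\mathbf G=PSL_2(\R)^n$, and let $\Gamma$ be the image in $\mathbf G$ of the stabilizer of $\fc\oplus\fc\fd^{-1}$ in $SL_2(\K)$. This is an irreducible non-uniform lattice. For $\alpha\in\R^n$ put
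$$
u(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad
g_\alpha=u(\alpha)\begin{pmatrix}T^{-1/2}&0\\0&T^{1/2}\end{pmatrix}.
$$
For a smooth function $F$ on $\Gamma\backslash\mathbf G$, let $\|F\|_d$ be the supremum of its derivatives of order at most $d$ along a fixed basis of the Lie algebra. Give $\Gamma\backslash\mathbf G$ and $\R^n/\fd^{-1}$ total mass one. There are $d\ge1$ and $0<\gamma<1$, depending only on $\K$, such that
\begin{align}
\int F_1(g'g)F_2(g')\,dg'&=\int F_1\int F_2+O\big(\|g\|^{-\gamma}\|F_1\|_d\|F_2\|_d\big)\qquad(g\in\mathbf G),\label{mix}\\
\int_{\R^n/\fd^{-1}}F(g_\alpha)\,d\alpha&=\int F+O\big(T^{-\gamma}\|F\|_d\big).\label{horo}
\end{align}
The first estimate is the decay of matrix coefficients \cite[Theorem 1.12, Corollary 3.5]{KM2}. The second is its standard consequence \cite[\S2.4]{KM1}: one thickens the closed horosphere by a small power of $1/T$ in the lower triangular directions, which are not expanded, and applies (\ref{mix}).

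Poisson summation in $b$ gives $\sum_\nu f(\nu)e(\alpha\nu)=c_1B^n\Theta(g_\alpha)$, where $|c_1|\asymp1$ and
$$
\Theta(g)=\sum_{v\in\fc\oplus\fc\fd^{-1}}\varphi_0(vg),\qquad
\varphi_0(\xi,\xi')=w_1(\lambda\xi)\,\N\xi^{it}\,\hat w_2(\lambda\xi').
$$
This is a function on $\Gamma\backslash\mathbf G$, and the support of $\varphi_0$ is uniformly bounded. Let $\mathsf m(g)$ be the minimum of $\prod_j|v_jg_j|$ over the non-zero $v\in\fc\oplus\fc\fd^{-1}$.

We claim that $\Theta(g_\alpha)$ is negligible when $\mathsf m(g_\alpha)\le V^{-4n}$. Let the minimum be attained at $v=(a_0,b_0)$. Then $0<\N a_0\le X^{1/2}V^{-4n}\le A^nV^{-3n}$. If $v'\notin\K v$, then $\N\det(v,v')\gg1$, so that $v'g_\alpha$ lies outside the support of $\varphi_0$. The first coordinates of the lattice vectors in $\K v$ form an ideal containing $a_0$. The claim now follows from (\ref{P}), with $\varphi(x)=\hat w_2(Tx(\alpha+b_0/a_0))$.

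Consequently we may multiply $\Theta$ by a smooth cut-off that equals one where $\mathsf m\ge V^{-4n}$ and is supported where $\mathsf m\gg V^{-4n}$. Such a cut-off with bounded derivatives is obtained by convolving an indicator with a fixed bump function on $\mathbf G$. Call the product $\Theta_1$. On its support the sum defining $\Theta$ has $V^{O(1)}$ terms. Hence the function
$$
F(g)=\Theta_1(g)\overline{\Theta_1(g\,u(-T\theta))}
$$
satisfies $\|F\|_d\ll V^{O(1)}$. Here and below the exponents $O(1)$ depend only on $\K$. Since $g_{\alpha-\theta}=g_\alpha u(-T\theta)$, the number $\mathcal A(\theta,h)$ equals, up to a negligible error, $|c_1|^2B^{2n}$ times the $h$-th Fourier coefficient of $\alpha\mapsto F(g_\alpha)$. Note that $B^{2n}\le XV^{2n}$.

Since $\N R\le\N Q$, there is a place $j$ with $R_j\ll T^{2/3}$. Let $\mathbf e_j$ be the corresponding basis vector of $\R^n$. Put $S=T^{\gamma/(4d)}$ and
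$$
F_S(g)=\frac1S\int_0^SF(g\,u(s\mathbf e_j))\,ds-\int F .
$$
Passing from $F$ to $F_S$ multiplies the Fourier coefficient with index $h\ne0$ by $S^{-1}\int_0^Se^{2\pi ih_js/T}ds$. This factor is $1+o(1)$ for $|h_j|\le2R_j$. By (\ref{mix}) we have $\int|F_S|^2\ll V^{O(1)}S^{-\gamma}$, and also $\||F_S|^2\|_d\ll V^{O(1)}S^{2d}$. By Bessel's inequality and (\ref{horo}), the left side of (\ref{corr}) is
$$
\ll1+X^2V^{4n}\int_{\R^n/\fd^{-1}}|F_S(g_\alpha)|^2d\alpha\ll X^2V^{O(1)}\big(S^{-\gamma}+T^{-\gamma/2}\big).
$$
This proves (\ref{corr}) if $\upsilon_0$ is small enough, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
Put $p^*=(-\nu,\fb,\fa)$. Admissibility is preserved by interchanging $p_2$ and $p_3$, which interchanges $h$ and $k$. It is also preserved by passing to $(p_1,p_4^*,p_3,p_2^*)$, which interchanges $h$ and $m$.

Let $\tau=\beta/(6n)$, and consider first the quadruples with $0<|k_j|\le T^\tau$ for all $j$. There are $O(XT^{n\tau+\eps})$ choices of $p_2,p_4$. Since $\log(\N\nu_1/\N\nu_3)\ll T^{-1/2}$, each choice determines both $\log(\N\fa_1/\N\fa_3)$ and $\log(\N\fb_1/\N\fb_3)$ within $O(T^{-1/2})$. At least one of $\N(\fa_1\fa_3)$ and $\N(\fb_1\fb_3)$ is $O(X)$. By Lemma \ref{l4} there are $O(XT^{\eps-\beta/3})$ choices of $p_1,p_3$, and so $O(X^2T^{\eps-\beta/6})$ quadruples. By symmetry, we may now assume that each of $h,k,m$ has a coordinate greater than $T^\tau$ in modulus.

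Next, the number of admissible quadruples with
\begin{equation}\label{mixed}
|k_j|\le Q_j,\qquad\min(|h_j|,|m_j|)\le R_j\qquad(1\le j\le n)
\end{equation}
is $O(\mathcal N(Q,R))$. To see this, fix the set of places at which $|h_j|\le R_j$. At the other places replace the coordinate $\nu_{2,j}$ in the middle entry of the second family (\ref{fam}) by $-\nu_{4,j}$. Each of our quadruples then gives a pair of points that agree. For fixed $\nu_2-\nu_4$ the replacement is a reflection, so it does not change the number of agreeing pairs within the second family. The assertion follows from (\ref{cs}).

Put $\upsilon=(2n+4)\sigma$ and $\sigma'=\sigma+\upsilon$. Choose $\sigma>0$ so small that
$$
\sigma'<\tau,\qquad\upsilon\le\upsilon_0,\qquad n\sigma'+2\sigma\le\upsilon_0/2 .
$$

Suppose that some $|k_j|\le T^{1-\upsilon}$. For each $j$ let $Q_j$ be the least power of two that is at least $\max(1,|k_j|)$. There are $O(L^n)$ possible $Q$, and (\ref{mixed}) holds with $R_j\asymp\min(T,T^{1+\sigma}/Q_j)$. As some $Q_j>T^\tau$, we have $\min R_j\ll T^{1-\upsilon}$. Lemma \ref{l5} with $V=T^\upsilon$ shows that there are $O(X^2T^{\eps-2\sigma})$ such quadruples.

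Suppose finally that all $|k_j|>T^{1-\upsilon}$. Then $\min(|h_j|,|m_j|)\le T^{\sigma'}$ at every place. The set $I$ of places with $|h_j|\le T^{\sigma'}$ is neither empty nor complete, because both $m$ and $h$ have a coordinate exceeding $T^\tau$. After interchanging $h$ and $k$, condition (\ref{mixed}) holds with
$$
(Q_j,R_j)=(T^{\sigma'},2C_0T)\quad(j\in I),\qquad(Q_j,R_j)=(2C_0T,T^{\sigma'})\quad(j\notin I).
$$
Lemma \ref{l5}, with $\sigma'$ in place of $\sigma$ and $V=T^{\upsilon_0}$, again gives $O(X^2T^{\eps-2\sigma})$. This proves Lemma \ref{l3}, and with it Theorems \ref{t1} and \ref{t2}.
\end{proof}

\end{document}
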